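\documentclass{amsart}

\usepackage{amssymb,amsmath,mathtools}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{discussion}[subsection]{}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\aHH}{\widetilde{\mathrm{HH}}}
\newcommand{\aHN}{\widetilde{\mathrm{HN}}}
\newcommand{\aOm}{\widetilde{\Omega}}
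\newcommand{\Kos}{\mathrm{Kos}}
\DeclareMathOperator{\Ddim}{Ddim}
\DeclareMathOperator{\level}{level}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\id}{id}

\title[Generation time for the diagonal]{Generation time for the diagonal of a smooth projective variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Diagonal dimension, level, Hochschild homology, Fano type, Kodaira--Spencer class, algebraic K-theory}
\subjclass[2020]{14F08 (primary), 18G80, 14J45, 19D55}

\begin{document}

\begin{abstract}
The diagonal dimension of a smooth projective variety counts the cones needed to build the diagonal from external products. In dimension $n$ it lies between $n$ and $2n$. For varieties defined over $\Qbar$ we show that it is $n$ if the variety is of Fano type, and $n+1$ otherwise. Over $\mathbb{C}$ there is one further obstruction, given by the Kodaira--Spencer class of the variety over $\BQ$, and we obtain an exact formula for all Fano varieties and all varieties not of Fano type. For instance, a very general principally polarized abelian variety has diagonal dimension $2n$.
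\end{abstract}

\maketitle

\section{Introduction}

The number of cones needed to pass from one object of a triangulated category to another is measured by \emph{level} \cite{ABIM}. Rouquier dimension \cite{Rouquier} records the best bound on level that holds for all objects at once. For a smooth projective variety $X$ the standard source of such bounds goes back to Beilinson \cite{Beilinson}: One builds the structure sheaf of the diagonal from external products. The optimal result of this method is the \emph{diagonal dimension}
\[
\Ddim X \coloneqq \min_{G,G'} \, \level^{G \boxtimes G'}_{X \times X}(\cO_\Delta) - 1
\]
of Ballard and Favero \cite{BF}, where $G$ and $G'$ are perfect complexes on $X$. It is the generation time for constructions that are functorial, and it bounds the Rouquier dimension from above.

If $X$ has dimension $n$, then $n \leq \Ddim X \leq 2n$; see \cite{Rouquier,BF}, and \cite{LP} for singular varieties and stacks. The value is $n$ for varieties with a suitable tilting bundle \cite{BF} and for toric varieties \cite{FH,HHL}. Olander \cite{Olander} showed that it is $2$ for curves of positive genus, as conjectured by Elagin and Lunts \cite{EL}. The level inequality for biexact functors of Letz and Stephan \cite[Theorem~A]{LS}, applied to the external product, shows that $\Ddim$ is subadditive. For a product of $n$ elliptic curves this gives $2n$ again, while for certain products of Fermat varieties one can do better; cf.\@ \cite{BFK}.

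In this paper we compute the diagonal dimension over an algebraically closed field $k$ of characteristic zero. Recall that $X$ is of \emph{Fano type} if there is an effective $\BQ$-divisor $\Gamma$ such that $(X,\Gamma)$ is klt and $-(K_X+\Gamma)$ is ample.

\begin{introthm} \label{intro:algebraic}
Let $X$ be a smooth projective variety of dimension $n$ that is defined over $\Qbar$. Then
\[
\Ddim X = \begin{cases} n & \text{if $X$ is of Fano type,} \\ n+1 & \text{otherwise.} \end{cases}
\]
\end{introthm}

This combines Theorems~\ref{fano_type_necessary}, \ref{upper_bound} and~\ref{fano_type_sufficient}. So, up to a retract and one additional step, every such variety has a resolution of the diagonal as short as that of projective space. Whether the additional step is needed characterizes one of the basic classes of birational geometry.

The hypothesis on the field of definition cannot be removed. Set $V = \Omega^1_{k/\BQ}$. The extension
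\[
0 \to V \otimes \cO_X \to \Omega^1_{X/\BQ} \to \Omega^1_{X/k} \to 0
\]
defines the Kodaira--Spencer class $\kappa \in H^1(X,T_X) \otimes V$, and it yields a Koszul resolution of $\omega_X$ with terms $\Sym^i V \otimes \Omega^{n-i}_{X/\BQ}$. Let $\lambda(X)$ be the least integer $a$ such that, in the derived category, $\omega_X$ splits off the part $i \leq a$ of this resolution. Then $0 \leq \lambda(X) \leq n$. One has $\lambda(X) = 0$ if $X$ is defined over $\Qbar$, and $\lambda(X) \geq a$ if $\kappa^a \neq 0$ in $H^a(X,\bigwedge^a T_X) \otimes \Sym^a V$.

\begin{introthm} \label{intro:general}
Let $X$ be a smooth projective variety of dimension $n$. Then
\[
\max\{n,2\lambda(X)\} \leq \Ddim X \leq \max\{n+1,2\lambda(X)\} .
\]
The first inequality is an equality if $X$ is Fano. The second is an equality if $X$ is not of Fano type.
\end{introthm}

The additional ingredient is Proposition~\ref{ks_bound}. By Theorem~\ref{intro:general}, the $n$-th power of an elliptic curve has diagonal dimension $n+1$ if the $j$-invariant is algebraic, and $2n$ if it is transcendental. In particular, Orlov's conjecture \cite{Orlov} that the Rouquier dimension equals $n$ is far from having a functorial version over $\mathbb{C}$. More examples are in Section~\ref{sec:examples}. One case is left undecided: If $X$ is of Fano type, but neither Fano nor defined over $\Qbar$, and $2\lambda(X) \leq n$, then we only show $\Ddim X \in \{n,n+1\}$.

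In Section~\ref{sec:length} we express $\Ddim X$ as the length of one Hochschild class. The lower bounds follow in Sections~\ref{sec:ks} and~\ref{sec:fano_type}. For the upper bounds we show that the identity functor of $\D(X)$ is a retract of a functor that factors through $\D(Y)$, where $Y$ is a projective space or, more generally, a product of a projective space with rational surfaces that carry the same transcendental parameters as $X$. We construct $Y$ in Section~\ref{sec:surfaces}. The functor is found in Section~\ref{sec:upper} using theorems of Goodwillie and Corti\~nas on relative K-theory.

The role of forms over $\BQ$ in infinitesimal K-theory, and the resulting contrast between $\Qbar$ and $\mathbb{C}$, are familiar from the work of Green and Griffiths on algebraic cycles \cite{GG}. Our treatment of varieties of Fano type is inspired by the computation of the K-theory of cones in \cite{CHWW}.

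\section{Hochschild classes and their length} \label{sec:length}

From now on a \emph{variety} is a smooth, connected, projective $k$-scheme, and $\D(X)$ is the dg category of perfect complexes on $X$. Complexes are indexed homologically. Both theorems are clear for a point, so we assume $n = \dim X \geq 1$. An object has $G$-level at most $m$ if it is a retract of an $m$-fold extension of finite sums of shifts of $G$.

\begin{discussion} \label{length}
Let $\cC$ be a small dg category over $k$ and $N$ a bimodule. The Hochschild complex $\HH(\cC,N)$ is the realization of the simplicial complex
\[
C_q = \bigoplus_{c_0,\ldots,c_q} N(c_q,c_0) \otimes \cC(c_{q-1},c_q) \otimes \cdots \otimes \cC(c_0,c_1) .
\]
The \emph{length} of a homology class is the least $m$ such that it comes from the subcomplex $q \leq m$. Length is invariant under quasi-equivalences, and it does not increase under the map induced by a dg functor and a morphism of bimodules. An element $\theta \in H_0N(c,c)$ defines a class $[\theta]$ of length zero.

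For a line bundle $L$ on $X$ we write $\HH(X,L)$ when $\cC = \D(X)$ and $N(E,F) = \RHom(E,F \otimes L)$. By the Hochschild--Kostant--Rosenberg theorem and Zariski descent \cite{Loday,Keller,Weibel},
\begin{equation} \label{hkr}
\HH(X,L) \simeq \bigoplus_p \mathrm{R}\Gamma(X,\Omega^p_X \otimes L)[p] .
\end{equation}
In particular $\HH_n(X,L) = H^0(X,\omega_X \otimes L)$. We let $\nu_X \in \HH_n(X,\omega_X^{-1}) = k$ be the class corresponding to $1$.

Pullback and multiplication by a section of a line bundle do not increase length. Neither does the pushforward $p_* \colon \HH(W,p^*L) \to \HH(X,L)$ along a morphism $p \colon W \to X$. If $p$ is surjective and $\dim W = n$, then $p_*$ is the trace of differential forms in degree $n$; this can be checked at the generic point, where $p$ is a finite separable field extension.
\end{discussion}

\begin{lemma} \label{ddim_length}
The diagonal dimension of $X$ is the length of $\nu_X$.
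\end{lemma}
\begin{proof}
Bimodules over $\cC = \D(X)$ are quasi-coherent complexes on $X \times X$ by \cite{Toen}. The representable ones are the external products, and the diagonal bimodule $\cC$ is $\cO_\Delta$. The latter is compact, and its bimodule dual $\cC^!$ is given by $\omega_X^{-1}[-n]$. Hence $M \otimes_{\cC^e} \cC^! \simeq \RHom(\cC,M)$ for every bimodule $M$. For $M = \cC$ this identifies $\nu_X$ with a non-zero multiple of the identity.

Let $\mathrm{Bar}_m$ be the part $q \leq m$ of the bar resolution of $\cC$. It follows that $\nu_X$ has length at most $m$ if and only if $\mathrm{Bar}_m \to \cC$ has a section. The bimodule $\mathrm{Bar}_m$ is an $(m+1)$-fold extension of sums of shifts of representables. So if there is a section, then $\Ddim X \leq m$ by compactness; see \cite[Proposition~2.2.4]{BVdB}. Conversely, the map from $\cC$ to the cone of $\mathrm{Bar}_m \to \cC$ is a composite of $m+1$ maps that are zero in homology. It vanishes when $\Ddim X \leq m$ by the ghost lemma \cite[Lemma~4.11]{Rouquier}.
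\end{proof}

\begin{discussion} \label{products}
We have $\Ddim \BP^b \leq b$ by \cite{Beilinson}, and
\[
\Ddim (X \times Y) \leq \Ddim X + \Ddim Y
\]
by \cite[Theorem~A]{LS}, or by Lemma~\ref{ddim_length} and the shuffle product. Moreover $\Ddim X \leq \Ddim(X \times \BP^b)$, since the pushforward from $(X \times \BP^b)^2$ to $X^2$ preserves the diagonal and external products.
\end{discussion}

The next lemma compares two varieties. For $Y$ of dimension $t$ set $\cL = \omega_X^{-1} \boxtimes \omega_Y$, and let
\[
\phi \colon \HH_{n-t}(X \times Y,\cL) \to \HH_n(X,\omega_X^{-1}) \otimes \HH_{-t}(Y,\omega_Y) \cong k
\]
be the projection to a K\"unneth component.

\begin{lemma} \label{comparison}
Suppose there is a morphism $\theta \colon E \to E \otimes \cL[t-n]$ in $\D(X \times Y)$ with $\phi[\theta] \neq 0$. Then $\Ddim X \leq \Ddim Y$.
\end{lemma}
\begin{proof}
For any $\cC$ and $N$, the dual of $\HH_0(\cC,N)$ is the space of bimodule maps from $N$ to the Serre bimodule $\cC^*$. If such a map $\gamma$ is non-zero on $[\theta]$, then its value $\gamma_E$ on the object $E$ is non-zero. The functional $\phi$ corresponds to $\alpha \boxtimes \id$, where $\alpha \colon \Delta_*\omega_X^{-1}[-n] \to \Delta_*\omega_X[n]$ is non-zero. After a twist, $\alpha$ is a morphism
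\[
\alpha \colon \Delta_*\omega_X^{-2}[-2n] \to \cO_\Delta .
\]
The space of such morphisms is Serre dual to $\Hom(\cO_\Delta,\cO_\Delta) = k$. Therefore $\alpha$ factors through every non-zero morphism $F \to \cO_\Delta$ in $\D(X \times X)$.

Let $\Psi \colon \D(X \times X) \to \D(X \times Y)$ be the convolution $E \circ -$. The hypothesis gives $\Psi(\alpha) \neq 0$. The right adjoint of $\Psi$ is the convolution with $E' = E^\vee \otimes \omega_X[n]$. Let $g \colon F \to \cO_\Delta$ be the fibre of the unit $\cO_\Delta \to E' \circ E$. Since $\Psi(g) = 0$, the morphism $\alpha$ does not factor through $g$, so $g = 0$. Thus $\cO_\Delta$ is a retract of $E' \circ E$. It remains to note that the exact functor $E' \circ - \circ E$ from $\D(Y \times Y)$ to $\D(X \times X)$ sends the diagonal to $E' \circ E$, and external products to external products.
\end{proof}

\section{Kodaira--Spencer classes} \label{sec:ks}

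In this section we compare Hochschild homology over $k$ and over $\BQ$. A tilde indicates that Hochschild complexes and differential forms are taken over $\BQ$. The formula \eqref{hkr} also holds for $\aHH$ and $\aOm$.

\begin{discussion} \label{koszul}
The complex $\aHH(X,L)$ is a module over $\Lambda \coloneqq \aHH(k) \simeq \Sym_k(V[1])$, and
\[
\aHH(X,L) \otimes_\Lambda k \simeq \HH(X,L) ;
\]
all tensor products over $\Lambda$ are derived. The Koszul resolution of $k$ over $\Lambda$ is the union of the submodules
\[
\Kos_a \coloneqq \Lambda \otimes_k \Sym^{\leq a}(V[2]) .
\]
For $x \in \HH_j(X,L)$ we let $\lambda(x)$ be the least $a$ such that $x$ lifts to $\aHH(X,L) \otimes_\Lambda \Kos_a$. The multiplication $\Kos_a \otimes_\Lambda \Kos_b \to \Kos_{a+b}$ shows that $\lambda$ is subadditive on external products.

Under \eqref{hkr}, the complex $\aHH(X,L) \otimes_\Lambda \Kos_a$ is the sum over $p$ of the hypercohomology of the complexes
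\[
\bigl[\Sym^a V \otimes \aOm^{p-a}_X \to \cdots \to V \otimes \aOm^{p-1}_X \to \aOm^p_X\bigr] \otimes L[p] .
\]
Hence $\lambda(\nu_X)$ is the number $\lambda(X)$ of the introduction. The part $i \geq a$ of the Koszul resolution of $\omega_X$ maps to $\Sym^a V \otimes \Omega^{n-a}_X[a]$. The resulting morphism from $\omega_X$ is contraction with $\kappa^a$, up to a non-zero scalar. So $\kappa^a \neq 0$ implies $\lambda(X) \geq a$. For $a = n$ this map of complexes is an isomorphism, and the converse holds as well.
\end{discussion}

\begin{proposition} \label{ks_bound}
Any class $x \in \HH_j(X,L)$ has length at least $2\lambda(x)$. In particular $\Ddim X \geq 2\lambda(X)$.
\end{proposition}
\begin{proof}
We assume that $x$ has length at most $2a+1$ and show $\lambda(x) \leq a$. Let $C_\bullet$ and $\widetilde{C}_\bullet$ be the simplicial complexes of \ref{length} over $k$ and over $\BQ$. Set $w = j-2a-1$, and apply the truncations $\tau_{\geq w}$ and $\tau_{<w}$ in each simplicial degree. The part $q \leq 2a+1$ of the realization $|\tau_{<w}C_\bullet|$ has homology in degrees less than $j$. Hence $x$ comes from $|\tau_{\geq w}C_\bullet|$.

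Now $\widetilde{C}_\bullet$ is a module over the simplicial ring $k^{\otimes_\BQ(\bullet+1)}$, whose realization is $\Lambda$. In each simplicial degree its homology is a free module, and the base change to $k$ is $C_\bullet$. So this base change commutes with truncation. For $M = |\tau_{\geq w}\widetilde{C}_\bullet|$ we obtain $M \otimes_\Lambda k \simeq |\tau_{\geq w}C_\bullet|$.

The homology of $M$ lies in degrees at least $w$, and the cone of $\Kos_a \to k$ is built from free $\Lambda$-modules on generators of degree at least $2a+2$. Their tensor product thus has homology in degrees at least $j+1$. Therefore $x$ lifts to $M \otimes_\Lambda \Kos_a$, which maps to $\aHH(X,L) \otimes_\Lambda \Kos_a$.
\end{proof}

\section{Cycles of minimal length} \label{sec:fano_type}

In this section we show that a cycle of length $n$ representing $\nu_X$ produces a klt boundary. We set $L = \omega_X^{-1}$ and $F = k(X)$.

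\begin{discussion} \label{generic_point}
The filtration by length gives a spectral sequence whose second page is the Hochschild homology of the graded category $H_*\cC$ with coefficients in $H_*N$. For perfect complexes over $F$ this is the category of finite dimensional graded $F$-vector spaces. By Morita invariance, the $q$-th column of the second page is $\Omega^q_F \otimes L_F$, in internal degree zero. So a non-zero class of degree $q$ over $F$ has length exactly $q$, and it is determined by the leading term of a cycle of that length.

The restriction of $\nu_X$ to $F$ is non-zero, and we recover $\Ddim X \geq n$. Suppose equality holds. The leading term of a cycle of length $n$ for $\nu_X$ is a Hochschild cycle
\[
\sum m \otimes a_1 \otimes \cdots \otimes a_n \quad \text{with } a_i \in \Ext^*(G,G) \text{ and } m \in \Ext^*(G,G \otimes L)
\]
homogeneous, where $G$ is the sum of the objects involved. These elements act on the total homology sheaf $\mathcal{F}$ of $G$, and so on its generic fibre $W$. The Morita isomorphism is given by the supertrace. Hence
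\begin{equation} \label{trace_formula}
\nu_X = \frac{1}{n!} \sum \pm \str(m \, da_1 \cdots da_n) \quad \text{in } \Omega^n_F \otimes L_F ,
\end{equation}
where the signs depend only on degrees, and the matrices are taken in an arbitrary homogeneous basis of $W$. The formula remains valid for homogeneous bases over any algebraic extension of $F$.

We consider words in finitely many letters: the elements $a_i$ and $m$ that occur, and the projections onto the graded pieces of $W$. A word containing $j$ letters of type $m$ gives a morphism $\mathcal{F} \to \mathcal{F} \otimes L^j$. Its ordinary trace on $W$ is regular in codimension one, so it lies in $H^0(X,L^j)$. Let
\[
R \subseteq \bigoplus_{j \geq 0} H^0(X,L^j)
\]
be the graded subalgebra generated by these traces. It is finitely generated, as it is a quotient of the ring of invariants of a tuple of matrices \cite{Procesi}.
\end{discussion}

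Let $F'$ be an algebraic extension of $F$ and $\tau$ a basis vector of $L_F \otimes_F F'$. Then the letters act on $W' = W \otimes_F F'$. The composition factors of $W'$ are graded, and they do not depend on $\tau$. We assume that they are absolutely simple, which holds once $F'$ contains a suitable finite extension of $F$.

\begin{lemma} \label{integrality}
Let $k \subseteq A \subseteq F'$, where $A$ is an algebraically closed field or a discrete valuation ring with fraction field $F'$. If $h/\tau^j \in A$ for all $j$ and all $h \in R_j$, then the $n$-form $\tau^{-1}$ dual to $\tau$ is a sum of forms $g_0 \, dg_1 \wedge \cdots \wedge dg_n$ with $g_i \in A$.
\end{lemma}
\begin{proof}
Every $A$-linear combination of words has its trace on $W'$ in $A$. By Newton's identities its eigenvalues are integral over $A$. So its trace on each composition factor $W''$ lies in $A$ as well.

The $A$-algebra $\mathcal{A}$ generated by the letters on $W''$ contains a basis of $\operatorname{End}_{F'}(W'')$. It is contained in the $A$-span of the dual basis for the trace form. If $A$ is a valuation ring, it follows that $\mathcal{A}$ preserves a lattice in $W''$. If $A$ is a field, then $\mathcal{A}$ is a matrix algebra over $A$ and preserves an $A$-form of $W''$. The lattice or form is graded, since the projections are among the letters.

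Thus $W'$ has a homogeneous basis in which the letters are block triangular and their diagonal blocks have entries in $A$. The right-hand side of \eqref{trace_formula} depends only on the diagonal blocks, and $\nu_X = \tau^{-1} \otimes \tau$.
\end{proof}

\begin{theorem} \label{fano_type_necessary}
If $\Ddim X = \dim X$, then $X$ is of Fano type.
\end{theorem}
\begin{proof}
We have $R \neq k$, since otherwise Lemma~\ref{integrality} with $A = k$ gives $\tau^{-1} = 0$. Choose $e \geq 2$ such that $R_e \neq 0$ generates the $e$-th Veronese subalgebra of $R$.

Let $F'$ be an algebraic closure of $F$, and $A$ the algebraic closure in $F'$ of the field generated by the ratios of elements of $R_e$. Choose $\tau$ with $\tau^e \in R_e$. Then $(h/\tau^j)^e \in A$ for $h \in R_j$, so Lemma~\ref{integrality} applies. As $\tau^{-1} \neq 0$, the field $A$ has transcendence degree $n$. Hence $L$ is big.

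Let $\mathfrak{b}$ be the base ideal of the linear system $R_e$. Consider a prime divisor over $X$, with valuation $v$ and log discrepancy $A_X(v)$, and set $\mu = v(\mathfrak{b})/e$. Then $v(h) \geq j\mu$ for all $h \in R_j$. Now take for $F'$ a sufficiently large finite extension of $F$ and for $A$ a valuation ring of $F'$ extending $v$, with ramification index $r$. We may assume there is an element $y \in F'$ with $v(y) = \mu$. Let $\tau_0$ generate $L$ at the centre of $v$, and set $\tau = y\tau_0$. By Lemma~\ref{integrality} the form $\tau^{-1} = \tau_0^{-1}/y$ is regular on $A$. Its order of vanishing is $rA_X(v) - 1 - r\mu$ by the ramification formula. Therefore
\[
A_X(v) > v(\mathfrak{b})/e .
\]

Let $D$ be a general divisor in the linear system $R_e$. This inequality and Bertini's theorem on a log resolution of $\mathfrak{b}$ show that $(X,D/e)$ is klt. Write $-K_X \sim_\BQ H + N$ with $H$ ample and $N$ effective. For small rational $\epsilon > 0$ and $\Gamma = (1-\epsilon)D/e + \epsilon N$ the pair $(X,\Gamma)$ is klt, and $-(K_X+\Gamma) \sim_\BQ \epsilon H$ is ample.
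\end{proof}

\section{Rational surfaces with moduli} \label{sec:surfaces}

K-theory only produces Hochschild classes that are defined over $\BQ$. In this section we make any class of this kind by multiplying with a variety of minimal diagonal dimension. For $k = \Qbar$ one can take a projective space, and the section is not needed.

\begin{discussion}
Let $t_1,\ldots,t_r \in k$ be distinct elements that include $0$, $1$ and $2$. Let $S$ be the blow-up of $\BP^2$, with coordinates $(x:y:w)$, at the collinear points $(0:t_j:1)$. We write $H$ for the class of a line, and $e_j$ for the canonical section of the exceptional curve $E_j$. There are factorizations
\[
y - t_jw = e_jf_j \quad \text{and} \quad x = \xi e_1 \cdots e_r ,
\]
where $f_j$ is a section of $H - E_j$, and $\xi$ is a section of $H - \sum E_j = -K_S - 2H$.
\end{discussion}

\begin{lemma} \label{surface_ddim}
$\Ddim S = 2$.
\end{lemma}
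\begin{proof}
We give a Hochschild $2$-cycle in the ordinary category of line bundles on $S$. This category maps to $\D(S)$, so the resulting class has length at most $2$.

We write $(P;a,b;m)$ for the chain that starts at the line bundle $P$, continues with multiplication by the sections $a$ and $b$, and has coefficient $m$. Writing $Pa$ for the target of $a$, the boundary is
\[
\partial(P;a,b;m) = (Pa;b;ma) - (P;ab;m) + (P;a;bm) .
\]
Consider the $1$-chain $\eta(P) = (P;w;y) - (P;y;w)$ with coefficients in $\cO(2H)$. It does not change when $y$ is replaced by $y - tw$. For a factorization $ef = y - tw$ set
\[
c(P;e,f) = (P;e,w;f) - (P;w,e;f) - (P;e,f;w) + (Pe;f,e;w) .
\]
Since $Pef = Pw$, expanding the boundary gives $\partial c(P;e,f) = \eta(Pe) - \eta(P)$.

Let $P_j = \cO(E_1+\cdots+E_j)$, so that $P_0 = \cO$ and $P_r\xi = \cO(H)$. Multiplying coefficients by $\xi$ turns the chains above into chains with coefficients in $\omega_S^{-1}$. The chain
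\[
h = (P_r;\xi,w;y) - (P_r;w,\xi;y) - (P_r;\xi,y;w) + (P_r;y,\xi;w)
\]
has boundary $\xi\eta(\cO(H)) - \xi\eta(P_r)$. Hence
\[
h + \xi\sum_{j=1}^r c(P_{j-1};e_j,f_j) - \xi \, c(\cO;y,1)
\]
is a cycle.

At the generic point we trivialize the line bundles so that $w = 1$ and $e_j = 1$. As in \ref{generic_point}, the class of the cycle is then obtained from $(P;a,b;m) \mapsto \pm\frac12 m \, da \wedge db$. The chains $c$ contribute zero, and $h$ contributes $\pm dx \wedge dy$. So the class is a non-zero multiple of $\nu_S$, and we conclude by Lemma~\ref{ddim_length}.
\end{proof}

\begin{lemma} \label{surface_ks}
Multiplication by $dt_j$ is the zero map $H^2(S,\omega_S) \to H^2(S,\aOm^1_S \otimes \omega_S)$ for every $j$.
\end{lemma}
\begin{proof}
We have to show that $dt_j$ lies in the image of the connecting map
\[
H^1(S,\Omega^1_S \otimes \omega_S) \to V \otimes H^2(S,\omega_S) = V .
\]
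A linear form on $V$ is a derivation $\delta$ of $k$. By Serre duality it annihilates the image if and only if $\kappa(\delta) = 0$, that is, if and only if $\delta$ extends to a derivation of $\cO_S$. Such an extension descends to a derivation of $\cO_{\BP^2}$ that preserves the ideals of the points $(0:t_j:1)$. We write it as $\delta_0 + \zeta$, where $\delta_0$ applies $\delta$ to coefficients and $\zeta$ is a vector field.

The derivation $\delta_0$ preserves the ideals of the three points with $t_j = 0,1,2$. So $\zeta$ vanishes at three points of the line $x = 0$. The tangent bundle restricts to $\cO(2) \oplus \cO(1)$ on a line, hence $\zeta$ vanishes along it. Thus $\delta_0$ preserves the ideals of all the points, and $\delta(t_j) = 0$.
\end{proof}

\begin{proposition} \label{absorb}
Let $x \in \HH_j(X,L)$ and $t \geq 2\lambda(x)$. There are a variety $Y$ with $\dim Y = \Ddim Y = t$ and a class in $\aHH_{j-t}(X \times Y,L \boxtimes \omega_Y)$ whose image in Hochschild homology over $k$ has K\"unneth component $x \otimes w_Y$, where $w_Y$ generates $\HH_{-t}(Y,\omega_Y) = H^t(Y,\omega_Y)$.
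\end{proposition}
\begin{proof}
Set $a = \lambda(x)$. For a subspace $U \subseteq V$ let $\Kos_a(U) = \Lambda \otimes_k \Sym^{\leq a}(U[2])$. The class $x$ lifts to $\aHH(X,L) \otimes_\Lambda \Kos_a(U)$ for some $U$ spanned by finitely many elements $dt_j$. Let $S$ be the surface defined by these $t_j$, and set
\[
Y = S^a \times \BP^{t-2a} .
\]
Then $\Ddim Y = t$ by Lemma~\ref{surface_ddim}, \ref{products} and \ref{generic_point}.

For any variety $Z$ the $\Lambda$-module $M_Z = \aHH(Z,\omega_Z)[\dim Z]$ has homology in non-negative degrees, and $H_0M_Z \cong k$. By Lemma~\ref{surface_ks} the subspace $U$ annihilates $H_0M_S$. Since $\Kos_1(U)$ is the cone of $\Lambda \otimes U[1] \to \Lambda$, there is a $\Lambda$-linear map $\Kos_1(U) \to M_S$ that is bijective on $H_0$.

The module $\Kos_a(U)$ is the $a$-th symmetric power of $\Kos_1(U)$ over $\Lambda$. In characteristic zero it is a summand of the tensor power. Taking external products, we obtain a map $\Kos_a(U) \to M_Y$ that is bijective on $H_0$. Its composite with the truncation $M_Y \to k$ is the augmentation, for a suitable choice of $w_Y$. The required class is the image of the lift of $x$ under
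\[
\aHH(X,L) \otimes_\Lambda \Kos_a(U) \to \aHH(X,L) \otimes_\Lambda M_Y \to \aHH(X \times Y,L \boxtimes \omega_Y)[t] . \qedhere
\]
\end{proof}

\section{Upper bounds from algebraic K-theory} \label{sec:upper}

We now realize Hochschild classes over $\BQ$ by complexes and by cycles. We first recall the results that make this possible.

\begin{discussion} \label{k_theory}
For a quasi-projective $k$-scheme $W$, possibly singular, let $\aHN(W)$ be negative cyclic homology over $\BQ$. There is a natural Chern character
\[
\ch \colon \K(W)_\BQ \to \aHN(W) .
\]
Its composite with $\aHN_0(W) \to \aHH_0(W)$ sends a perfect complex $E$ to $[\id_E]$. The further image in $H^p(W,\Omega^p_W)$ is the usual $\ch_p(E)$, up to a non-zero constant. Connes' operator defines a map $B \colon \aHH_j(W) \to \aHN_{j+1}(W)$, which is compatible with the de Rham differential on forms. All these theories satisfy Zariski descent, and they can be computed from the dg category of perfect complexes; see \cite{Loday,Keller,Weibel}.

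Let $\K^{\inf}$ be the fibre of $\ch$. We use two theorems.
\begin{enumerate}
\item $\K^{\inf}$ sends nilpotent closed immersions to equivalences. This is the theorem of Goodwillie \cite{Goodwillie} combined with Zariski descent.
\item $\K^{\inf}$ sends abstract blow-up squares to cartesian squares. This rests on the excision theorem of Corti\~nas \cite{Cortinas}; see \cite[Theorem~4.6]{CHSW} or \cite[Appendix~A]{LT}.
\end{enumerate}
\end{discussion}

\begin{proposition} \label{realize_complex}
Let $\cL$ be a line bundle on a variety $Z$. Then $\aHH_{-1}(Z,\cL)$ is spanned over $\BQ$ by the classes $[\theta]$ of morphisms $\theta \colon E \to E \otimes \cL[1]$ in $\D(Z)$.
\end{proposition}
\begin{proof}
Let $Z' = \Spec_Z(\cO_Z \oplus \cL)$ be the trivial square-zero extension. Choose a vector bundle $G$ that generates $\D(Z)$, and a finite affine cover of $Z$. Let $A$ and $M$ be the \v{C}ech complexes of $\mathcal{E}nd(G)$ and $\mathcal{E}nd(G) \otimes \cL$. Then $A$ is a dg algebra and $M$ a bimodule. The pullback of $G$ generates the perfect complexes on $Z'$, and its endomorphism dg algebra is $A' = A \oplus M$.

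The projection $\delta \colon A' \to M$ is a derivation. It defines a morphism $A' \to M[1]$ in the derived category of bimodules, and so a map
\[
\partial \colon \aHH(A') \to \aHH(A',M[1]) \to \aHH(A,M[1]) .
\]
For a perfect $A'$-module $E'$ it sends $[\id_{E'}]$ to a class $[\theta]$ with $E = E' \otimes_{A'} A$. On chains $\partial$ is the cap product
\[
a_0 \otimes a_1 \otimes \cdots \otimes a_q \mapsto \pm \bar{a}_0\delta(a_1) \otimes \bar{a}_2 \otimes \cdots \otimes \bar{a}_q ,
\]
where the bar denotes the image in $A$.

We regard chains of $\aHH(A,M)$ as chains of $\aHH(A')$. Of the cyclic rotations occurring in $B(m \otimes a_1 \otimes \cdots \otimes a_q)$, the map $\partial$ kills all but $1 \otimes m \otimes a_1 \otimes \cdots \otimes a_q$. Hence $\partial Bx = \pm x$ for every $x \in \aHH_{-1}(A,M)$. The class $Bx \in \aHN_0(Z')$ restricts to zero on $Z$. By \ref{k_theory}(1) it is the Chern character of an element of $\K_0(Z')_\BQ$, and the claim follows by applying $\partial$.
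\end{proof}

\begin{theorem} \label{upper_bound}
For any variety $X$ of dimension $n$ one has
\[
\Ddim X \leq \max\{n+1,2\lambda(X)\} .
\]
\end{theorem}
\begin{proof}
Let $t$ be the right-hand side. Replacing $X$ by $X \times \BP^{t-n-1}$ does not increase $\lambda(X)$ by \ref{koszul}, and does not decrease $\Ddim X$ by \ref{products}. So we may assume $t = n+1$.

Proposition~\ref{absorb} for $\nu_X$ yields a variety $Y$ with $\dim Y = \Ddim Y = n+1$, and a class in $\aHH_{-1}(X \times Y,\omega_X^{-1} \boxtimes \omega_Y)$ on which the functional $\phi$ is non-zero. By Proposition~\ref{realize_complex} there is a morphism $\theta$ with $\phi[\theta] \neq 0$. Now Lemma~\ref{comparison} applies.
\end{proof}

\begin{remark}
If $X$ is defined over $\Qbar$, then $Y = \BP^{n+1}$. The proof gives a Fourier--Mukai functor $\D(X) \to \D(\BP^{n+1})$ whose unit of adjunction is a split monomorphism. In particular this functor is faithful.
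\end{remark}

\subsection{Varieties of Fano type}

To save one more step we have to take $\dim Y = \dim X$. Instead of a square-zero extension we use a family of cones over $X$, which requires an ample line bundle.

\begin{proposition} \label{realize_cycle}
Let $X$ and $Y$ be varieties of dimension $n$. On $Z = X \times Y$ let $\cL = L \boxtimes L'$ be a line bundle with $L$ ample. Let $\beta \in H^n(Z,\Omega^n_Z \otimes \cL^{-1})$, and suppose $\int_Z \beta \wedge x \neq 0$ for some $x \in H^n(Z,\aOm^n_Z \otimes \cL)$. Then there are a variety $W$ of dimension $n$, a morphism $i \colon W \to Z$ and a section $s$ of $i^*\cL$ such that $\int_W s \cdot i^*\beta \neq 0$.
\end{proposition}
\begin{proof}
Let $T = \Spec_Z \Sym \cL^{-1}$, with its tautological section $s$ of $\cL$, and let $T' = \Spec_Z \Sym \cL$, with zero section $D$. They glue along the complement $Q$ of the zero sections to a $\BP^1$-bundle $\widehat{P}$ over $Z$. The section $s$ has a simple pole along $D$.

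For the projection $f \colon Z \to Y$ set
\[
\mathcal{R} = \cO_Y \oplus \bigoplus_{j \geq 2} f_*\cL^j , \quad C = \Spec_Y \mathcal{R} \quad \text{and} \quad P = \Proj_Y \mathcal{R}[u] ,
\]
where $u$ has degree one. Since $L$ is ample, the projective scheme $P$ is the union of $C$ and $T$ along $Q$. There is a proper morphism $g \colon \widehat{P} \to P$ that contracts $D$ to the vertex section $Y \subseteq C$ and is an isomorphism elsewhere. As we omitted $j = 1$, it maps the thickening $2D$ into $Y$. By \ref{k_theory} the map of relative theories
\begin{equation} \label{excision}
\K^{\inf}(P,Y) \to \K^{\inf}(\widehat{P},2D)
\end{equation}
is an equivalence.

First we construct a vector bundle on $P$. Using $\cL \subseteq \cO_{T'}$, we regard $x$ as a class in $\aHH_0(T')$ that vanishes on $D$. Let $b = Bx \in \aHN_1(T')$, and let
\[
\gamma = \delta(b|_Q) \in \aHN_0(P,Y) ,
\]
where $\delta$ is the Mayer--Vietoris boundary for $P = C \cup T$. The theory $\aHN(\widehat{P},2D)$ is the fibre of
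\[
\aHN(T) \oplus \aHN(T') \to \aHN(Q) \oplus \aHN(2D) .
\]
As $b$ is defined on $T'$, the pullback $g^*\gamma$ is, up to sign, the boundary of $b|_{2D} \in \aHN_1(2D)$. The latter class vanishes on $D$, so it comes from K-theory by \ref{k_theory}(1). Hence $g^*\gamma$ maps to zero in $\K^{\inf}_{-1}(\widehat{P},2D)$. By \eqref{excision} the class $\gamma$ comes from $\K_0(P,Y)_\BQ$. Passing to forms, we find that
\[
\delta(dx) \in H^{n+1}(P,\Omega^{n+1}_P)
\]
is a linear combination of classes $\ch_{n+1}(E)$ of vector bundles $E$ on $P$.

Near the vertex section, every function on $P$ is the sum of a function on $Y$ and a function whose pullback vanishes to order two along $D$. Since $\dim Y = n$, all $(n+1)$-forms on $P$ pull back to sections of $\Omega^{n+1}_{\widehat{P}}(-D)$. On the other hand $s\beta \in H^n(\widehat{P},\Omega^n_{\widehat{P}}(D))$. We obtain a linear form
\[
I \colon H^{n+1}(P,\Omega^{n+1}_P) \to k , \quad I(\rho) = \int_{\widehat{P}} s\beta \wedge g^*\rho .
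\]
Let $v$ be a local fibre coordinate on $T'$. On \v{C}ech cochains we can write $x = vx_0$ and $s\beta = v^{-1}\beta_0$, with $x_0$ and $\beta_0$ forms on $Z$. We have $\beta_0 \wedge dx_0 = 0$ for degree reasons, so $s\beta \wedge dx = \pm v^{-1}dv \wedge \beta \wedge x$ on $Q$. Integrating over the fibres of $\widehat{P} \to Z$ gives
\[
I(\delta(dx)) = \pm\int_Z \beta \wedge x \neq 0 .
\]
Therefore $I(\ch_{n+1}E) \neq 0$ for some vector bundle $E$ on $P$.

It remains to move this class away from the vertex section. Let $P_1 \to P$ be the bundle of complete flags in $E$, of relative dimension $e$. The same formula on $P_1 \times_P \widehat{P}$ defines a linear form $I_1$ on $H^c(P_1,\Omega^c_{P_1})$ for $c = n+1+e$. By the projection formula, $I_1$ is non-zero on the product of $\ch_{n+1}(E)$ with the $e$-th power of a relatively ample class. On $P_1$ this product is a polynomial in the first Chern classes of very ample line bundles. So there are very ample line bundles $H_1,\ldots,H_c$ with
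\[
I_1(c_1(H_1) \cdots c_1(H_c)) \neq 0 .
\]
Let $W$ be the intersection of general divisors in these $c$ linear systems. It misses the preimage of $Y$, which has dimension $c-1$. Hence $W$ lies over $T$, and it is smooth and projective of dimension $n$. The product of the Chern classes is the fundamental class of $W$, which lifts to cohomology with support in $W$. Thus the value of $I_1$ on it is $\pm\int_W s\beta$. Some connected component of $W$ has the required property.
\end{proof}

\begin{theorem} \label{fano_type_sufficient}
Let $X$ be a variety of dimension $n$. Then $\Ddim X = n$ in each of the following cases:
\begin{enumerate}
\item $X$ is Fano and $2\lambda(X) \leq n$;
\item $X$ is of Fano type and defined over $\Qbar$.
\end{enumerate}
\end{theorem}
\begin{proof}
We first find a generically finite surjection of varieties $p \colon X' \to X$, an ample line bundle $L$ on $X'$, a morphism $\sigma \colon L \to p^*\omega_X^{-1}$, and a class $\nu' \in \HH_n(X',L)$ such that
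\[
p_*(\sigma\nu') = \nu_X \quad \text{and} \quad 2\lambda(\nu') \leq n .
\]
In case (1) we take $X' = X$ and $L = \omega_X^{-1}$.

In case (2), a model of $X$ over $\Qbar$ is again of Fano type, as one sees by spreading out a boundary together with a log resolution and specializing. The diagonal dimension does not increase under field extension. So we may assume $k = \Qbar$, and then $\lambda$ is always zero. Let $\Gamma$ be a klt boundary with $-(K_X+\Gamma)$ ample, and $\mu \colon X_1 \to X$ a log resolution. Adding a small effective exceptional divisor to $\mu^*\Gamma$, we obtain an effective $\BQ$-divisor $\Gamma_1$ with simple normal crossing support such that $-\mu^*K_X - \Gamma_1$ is ample. We can arrange that every coefficient of $\Gamma_1$ is smaller than the log discrepancy of the corresponding divisor over $X$.

By Kawamata's covering lemma \cite[Proposition~4.1.12]{Lazarsfeld} there is a finite surjection $X' \to X_1$, with $X'$ smooth, such that the pullback $\Gamma'$ of $\Gamma_1$ is integral. Then $L = p^*\omega_X^{-1}(-\Gamma')$ is ample, and we let $\sigma$ be the inclusion. By the ramification formula, the condition on the coefficients gives $K_{X'/X} \geq \Gamma'$. Hence $p^*\nu_X$ is divisible by $\sigma$, and we define $\nu'$ by $\sigma\nu' = p^*\nu_X/\deg p$.

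In both cases we now apply Proposition~\ref{absorb} to $\nu'$ with $t = n$. We obtain a variety $Y$ with $\dim Y = \Ddim Y = n$ and, for $\cL = L \boxtimes \omega_Y$, a class $x \in H^n(X' \times Y,\aOm^n \otimes \cL)$ with K\"unneth component $\nu' \otimes w_Y$. Let $w_X$ generate $H^n(X,\omega_X)$, and set
\[
\beta = (\sigma \cdot p^*w_X) \boxtimes \nu_Y \in H^n(X' \times Y,\Omega^n \otimes \cL^{-1}) .
\]
Only this K\"unneth component of $x$ pairs with $\beta$. Since $p_*(\sigma\nu') = \nu_X$, we get $\int \beta \wedge x \neq 0$.

Let $W$ and $s$ be as in Proposition~\ref{realize_cycle}, and let $\pi \colon W \to X$ and $q \colon W \to Y$ be the induced morphisms. The class
\[
\psi = \sigma \cdot s \cdot q^*\nu_Y \in \HH_n(W,\pi^*\omega_X^{-1})
\]
has length at most $n$, because $\nu_Y$ does. Moreover $\int_W \pi^*w_X \cdot \psi \neq 0$. So $\pi$ is surjective and $\pi_*\psi$ is a non-zero multiple of $\nu_X$. By \ref{length} it has length at most $n$, and Lemma~\ref{ddim_length} finishes the proof.
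\end{proof}

\begin{proof}[Proof of Theorems~\ref{intro:algebraic} and~\ref{intro:general}]
The two inequalities in Theorem~\ref{intro:general} follow from \ref{generic_point}, Proposition~\ref{ks_bound} and Theorem~\ref{upper_bound}. If $2\lambda(X) > n$, then the bounds coincide. Otherwise they are $n$ and $n+1$. The value is then $n$ for Fano varieties by Theorem~\ref{fano_type_sufficient}(1), and $n+1$ for varieties not of Fano type by Theorem~\ref{fano_type_necessary}. For Theorem~\ref{intro:algebraic} we have $\lambda(X) = 0$, and we use Theorem~\ref{fano_type_sufficient}(2) as well.
\end{proof}

\section{Examples} \label{sec:examples}

In this section $k = \mathbb{C}$. Consider a family of varieties defined over $\Qbar$, with smooth irreducible base. For a complex point lying over the generic point of the base, the derivations of $\mathbb{C}$ surject onto the tangent space. For such a very general member, $\kappa^a$ is non-zero exactly when the $a$-fold products of the usual Kodaira--Spencer classes of the family do not all vanish.

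\begin{example}
Let $E$ be an elliptic curve and $X = E^a \times \BP^{n-a}$ with $1 \leq a \leq n$. Then $X$ is not of Fano type. If $j(E)$ is algebraic, then $\Ddim X = n+1$. If $j(E)$ is transcendental, then $\kappa^a \neq 0$, and $\lambda(X) = a$ by subadditivity. Hence
\[
\Ddim X = \max\{n+1,2a\} .
\]
So the level inequality for the external product is sharp for $E^n$ when $j(E)$ is transcendental, and it is off by $n-1$ otherwise. By Theorem~\ref{intro:general}, the diagonal dimensions of complex varieties of dimension $n$ are precisely $n$, $n+1$ and the even integers between $n$ and $2n$.
\end{example}

\begin{example}
For principally polarized abelian varieties of dimension $n$, the $n$-th power of a Kodaira--Spencer class is a multiple of the determinant of a symmetric $n \times n$ matrix. So the very general one has diagonal dimension $2n$. Every abelian variety over $\Qbar$ has diagonal dimension $n+1$.
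\end{example}

\begin{example}
Let $X \subseteq \BP^{n+1}$ be a smooth hypersurface of degree $d$. The Kodaira--Spencer classes act on primitive Hodge cohomology by multiplication in the Jacobian ring, which is generated in degree one; see \cite[Chapter~6]{Voisin}.

If $d \geq n+2$, then $n$-fold products of these classes act non-trivially on $H^{n,0}$. The diagonal dimension is therefore $2n$ for very general $X$, and $n+1$ for $X$ defined over $\Qbar$. For quartic K3 surfaces the two values are $4$ and $3$.

If $d = n+1$, then $X$ is Fano, so $\Ddim X = n$ when $X$ is defined over $\Qbar$. For $n \geq 5$ the $(n-2)$-fold products act non-trivially on $H^{n-1,1}$. Hence a very general such $X$ has $\Ddim X \geq 2n-4 > n$.
\end{example}

\begin{example}
A surface has diagonal dimension $4$ if and only if $\kappa^2 \neq 0$. This class lies in $H^2(X,\omega_X^{-1}) \otimes \Sym^2 V$, so it vanishes when $H^0(X,\omega_X^2) = 0$. Thus every rational or ruled surface that is not of Fano type has diagonal dimension $3$. This applies to the blow-up of $\BP^2$ at nine or more general points, although that surface has a full exceptional collection.
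\end{example}

\end{document}
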